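\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pk}{\mathbb{CP}^{k-1}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

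\begin{document}

\title[Abelian Vortices With Common Zeros]{Dynamics of Abelian Vortices With Common Zeros in the Adiabatic Limit, and Blow-up of Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemann surface, we study the hyperbolic Yang-Mills-Higgs equations for $k\geq2$ sections of a line bundle, with a coupling parameter $s$. As $s\to\infty$ they formally reduce to the wave map equation with target $\pk$. We start from smooth wave map data $(w_0,w_1)$ and insert finitely many simple common zeros. Without zeros, the solutions converge to the smooth wave map with these data. We prove that this fails as soon as one zero lies at a point where $\bar\p w_0\neq0$. The vortex at that point, whose initial size is $1/s$, inflates into a holomorphic sphere of size $|\p_{\bar z}w_0|\,t^2/|\log t|$, independent of $s$. Every limit is therefore a second, singular, wave map with the same Cauchy data. No symmetry is assumed. At $s=\infty$, on a flat domain, the same analysis produces finite energy wave maps into $S^2$ or $\pk$ that blow up with any prescribed smooth radiation, at any finite set of points where its differential is nonzero.
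\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a Hermitian line bundle over a closed Riemann surface $\Sigma$ with a K\"ahler metric, and let $k\geq2$. The vortex equations describe the minima of the functional
\[
YMH_s(D,\phi)=\frac1{s^2}\|F_D\|_{L^2}^2+\|D\phi\|_{L^2}^2+\frac{s^2}4\big\||\phi|^2-1\big\|_{L^2}^2,
\]
where $D$ is a unitary connection and $\phi$ is a $k$-tuple of sections. In the adiabatic, or strong coupling, limit $s\to\infty$ the theory is expected to become the sigma model with target $\pk$. Liu \cite{L} proved Baptista's conjecture \cite{Ba} that, on vortices without common zeros, the $L^2$ metric of the moduli space converges to the $L^2$ metric of the space of holomorphic maps. He also explained why the argument breaks down at a common zero. In the static problem such a zero becomes a point bubble, which carries off energy and degree and leaves the limiting map unchanged \cite{HJS}, \cite{Do}.

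These metrics matter because their geodesics approximate slow motion \cite{M}, \cite{St}, \cite{Sp}. The question behind the conjecture is whether the true dynamics of vortices converges to that of the sigma model, and what common zeros do to it. This is the question we address.

Put $\ep=1/s$, and let $E_D$ and $B_D$ be the electric and magnetic fields of a connection over $\mathbb R\times\Sigma$. The true dynamics is governed by the Lagrangian density
\begin{equation}\label{Lag}
\cL=\tfrac12\big(|D_0\phi|^2-|D\phi|^2+\ep^2|E_D|^2-\ep^2B_D^2-V^2\big),\qquad V=\frac{1-|\phi|^2}{2\ep}.
\end{equation}
We identify a point $l\in\pk$ with the orthogonal projection onto $l$, and the tangent space at $l$ with $\Hom(l,l^\perp)$. Projective lines then have area $\pi$, and the gauge invariant matrix $P=\phi\phi^*$ can be compared with maps into $\pk$. The wave map equation reads $\p^\nu[\p_\nu u,u]=0$. A \emph{weak wave map} is a distributional solution with bounded energy.

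Fix smooth Cauchy data $(w_0,w_1)$, and let $w$ be the smooth wave map that they generate for a short time. Fix also distinct points $x_1,\dots,x_N\in\Sigma$, where $N\geq0$. For large $s$ the vortex equations for one section have a unique solution $v$, up to gauge, on a line bundle $L_0$ and with divisor $x_1+\dots+x_N$ \cite{Br}. Regard $w_0$ as a line subbundle of $\Sigma\times\CC^k$, and give $L=L_0\otimes w_0^{-1}$ the product connection. Then $v$ is a section of $L\otimes w_0\subset L\otimes\CC^k$, that is, a $k$-tuple that represents $w_0$ and has common zeros at the $x_j$. We take as initial data
\begin{equation}\label{data}
\phi=v,\qquad D_0\phi=w_1v,\qquad E_D=0,
\end{equation}
and write $P_s=\phi\phi^*$ for the resulting global solution.

Near $x_j$ we use a holomorphic coordinate $z$, centered at $x_j$, in which the metric is $(1+O(|z|^2))|dz|^2$. Set
\[
b_j=\p_{\bar z}w_0(x_j)\in T_{w_0(x_j)}\pk,\qquad Q_j(z)=[z:b_j],\qquad \la(t)=\frac{t^2}{|\log t|}.
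\]
Here $[z:b]$ is the line spanned by $z\mathbf e+b\mathbf e$, for $0\neq\mathbf e\in w_0(x_j)$. If $b\neq0$ this is a \emph{lump}: a holomorphic sphere of degree one and size $|b|$.

\begin{theorem}[Main Theorem]\label{main}
With the notation above, the following statements hold.
\begin{enumerate}
\item[(i)] Suppose that $b_j\neq0$. If $s\to\infty$ and $t\to0^+$ in any way such that $s\la(t)\to\infty$, then
\[
P_s(t,\la(t)z)\to Q_j(z)\quad\text{in }L^2_{loc}(\CC).
\]
\item[(ii)] Every sequence $s\to\infty$ has a subsequence along which $P_s$ converges in the space $C_{loc}([0,\infty);L^2)$ to a weak wave map $u$ with Cauchy data $(w_0,w_1)$. If $b_j\neq0$, every such limit satisfies $u(t,\la(t)z)\to Q_j(z)$ in $H^1_{loc}(\CC)$ as $t\to0^+$. In particular $u(t)\neq w(t)$ for all small $t>0$. If all the $b_j$ are nonzero, then $\deg u(t)=\deg w_0+N$ for small $t>0$, and
\begin{equation}\label{decomp}
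\Big\|u(t)-w_0-\sum_j\zeta_j\Big(Q_j\Big(\frac z{\la(t)}\Big)-Q_j(\infty)\Big)\Big\|_{H^1}+\|\p_tu(t)-\p_tw(0)\|_{L^2}\to0,
\end{equation}
where $\zeta_j$ is a fixed cutoff function equal to $1$ near $x_j$.
\item[(iii)] Let $w$ be smooth on $[0,t_1]$. If $N=0$, or more generally if $\p_{\bar z}w(t,x_j)=0$ for all $j$ and all $t\in[0,t_1]$, then $P_s\to w$ in $C([0,t_1];L^2)$.
\end{enumerate}
\end{theorem}

Thus the expected limit is correct without common zeros, and wrong for generic data with common zeros. Unlike its static counterpart, the bubble does not remain a point. It returns its energy and degree to the map at once. Our estimates also hold at $s=\infty$, where reversing time turns inflation into collapse.

\begin{theorem}[Blow-up with Prescribed Radiation]\label{blowup}
Let $\Sigma$ be a flat torus, let $(w_0,w_1)$ be any smooth data, and let $x_1,\dots,x_N$ be any distinct points at which $\bar\p w_0\neq0$. There are $t_0>0$ and a wave map
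\[
u\in C((0,t_0];H^1)\cap C^1((0,t_0];L^2)
\]
that satisfies \eqref{decomp} as $t\to0^+$ and equals $w$ outside the light cones issuing from the points $(0,x_j)$. Locally in $\{t>0\}$, it is one of the finite energy solutions given by the well-posedness theory (Theorem \ref{Tataru}).
\end{theorem}

For $k=2$ the target is the round sphere. Since $u=w$ outside the cones, the theorem carries over to the plane, and solutions built at different points can be glued. Conjugating the target exchanges $\p$ and $\bar\p$. Blow-up with radiation $(w_0,w_1)$ can therefore be arranged at any finite set of points where $dw_0\neq0$.

We now compare these statements with earlier work. For $k=1$ a vortex has no size parameter, and at large $s$ it moves as a small particle or string; see \cite{CJ}. For $k\geq2$ the size parameter and the formal relation to the sigma model are discussed by Hindmarsh \cite{Hi}. We know of no earlier rigorous treatment of the time dependent limit in this case.

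Blow-up of equivariant wave maps was established in \cite{KST}, \cite{RS} and \cite{RR}. Krieger, Miao and Schlag \cite{KMS} treated non-equivariant perturbations of the solutions of \cite{KST}, and the recent preprint \cite{HS} constructs singularities whose bubble is a prescribed harmonic immersion. Closest to Theorem \ref{blowup} are two corotational results. Rodriguez \cite{R} found the rate $t^2/|\log t|$ for the threshold solution, whose radiation is a harmonic map. Jendrej, Lawrie and Rodriguez \cite{JLR} prescribed radiation behaving like $r^\nu$ with $\nu>9/2$, and noted that their method could also treat $\nu=1$. Our constant agrees with their formula at $\nu=1$. To our knowledge the radiation has not been prescribed before without symmetry. In higher equivariance classes smooth radiation is impossible \cite{JYZ}. For the harmonic map heat flow, blow-up at prescribed points is due to D\'avila, del Pino and Wei \cite{DPW}, and bubbles emerging from a point appear in Topping \cite{To}.

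From \cite{R} and \cite{JLR} we take the idea of playing the energy against a one-sided virial inequality. We also use a relative energy in the spirit of Struwe \cite{Str}, an isoperimetric inequality of the kind proved by Ziltener \cite{Z}, and Shatah's passage to the limit in conservation laws \cite{Sh}. The new difficulties are the absence of symmetry and the massive fields, which oscillate with frequency $s$ while the bubble grows from size $1/s$ to a size independent of $s$. We do not linearize around a soliton. We follow one gauge invariant integral, a dipole moment, and remove the oscillations by complex gauge transformations that solve the linearized Kazdan-Warner equation.

\section{Backgrounds and Statements of the Results}

We write $\ip\cdot\cdot$ for the real part of a Hermitian product, $\|\cdot\|$ for the norm of $L^2(\Sigma)$, and $\int$ for the integral over $\Sigma$. Derivatives without an index are spatial. For a spatial one-form $X$ we put $X_\pm=X_1\pm iX_2$ in an oriented orthonormal frame.

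Fix disjoint coordinate discs $\cU_j=\{|z|<3r_0\}$ around the $x_j$. In local computations there, the subscripts $\pm$ refer to the coordinate frame and densities refer to Euclidean area. The Dirichlet density and the densities $|\psi|^2$, $\omega$, $U$ defined below are conformally invariant. Other densities change by a harmless factor $1+O(|z|^2)$. The curvature of $\Sigma$ matters only through Hessians, and we display those terms.

Smooth data satisfying Gauss's law $\ep^2\dv E_D=\ip{i\phi}{D_0\phi}$, such as \eqref{data}, have global smooth solutions. For the plane and $k=1$ this goes back to Moncrief \cite{Mo}. In general, $D_\nu\phi$ and $F_D$ satisfy covariant wave equations. Their right hand sides consist of quadratic terms in $(D_\nu\phi,F_D)$ with bounded coefficients and of linear terms with coefficients $O(1+|\phi|^2)$. For fixed $s$, conservation of energy and Ladyzhenskaya's inequality then give a linear Gronwall inequality for the energy of $(D_\nu\phi,F_D)$.

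\subsection{The two families of solutions}
We treat together two families, with parameters $(\ep,\mu)$. The first is \eqref{data}, with $\ep>0$ and $\mu=0$.

The second has $\ep=0$ and $\mu>0$, and is used only when all the $b_j$ are nonzero. Here $|\phi|=1$, $V=0$, and \eqref{Lag} is the wave map Lagrangian for $P$, the connection being determined by $\ip{i\phi}{D_\nu\phi}=0$. Its data are given in \eqref{lumpdata} below.

\subsection{The fields relative to $w$}
Let $\cT=\Hom(w,w^\perp)=w^*T\pk$, and let $\gamma_\nu\in\cT$ be the derivatives of $w$. Then $\na^\nu\gamma_\nu=0$ and $\gamma_+(0,x_j)=2b_j$. Near $(0,x_j)$ we fix a unitary trivialization of $\cT$ whose connection form vanishes at that point.

The splitting $\CC^k=w\oplus w^\perp$ gives $\phi=(v,\chi)$, where $v$ is a section of $L_0=L\otimes w$ and $\chi$ is a section of $L_0\otimes\cT$. It also gives
\[
D_\nu=\na_\nu+\Gamma_\nu,\qquad\Gamma_\nu(v,\chi)=(-\gamma_\nu^*\chi,\gamma_\nu v),
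\]
where $\na$ preserves the splitting. On $L_0$ we write $\na=d-i\cA$ and $d\cA=dt\wedge E+B\,\mathrm{vol}$. A dot denotes $\na_0$. Put
\begin{gather*}
\psi=\na_+\phi=(\psi_v,\psi_\chi),\qquad\beta=\ep B-V,\qquad Z=(\dot\phi,\ep E,\psi,\beta),\\
e=\tfrac12\big(|\dot\phi|^2+|\na\phi|^2+\ep^2|E|^2+\ep^2B^2+V^2\big),\\
\alpha=\ip{i\phi}{\na\phi}=\alpha_v+\alpha_\chi,\qquad\omega=B+*d\alpha .
\end{gather*}
The vortex equations are $\psi=\beta=0$. Since $|\psi|^2=|\na\phi|^2-*d\alpha-B|\phi|^2+O(|\chi|^2)$, the Bogomolny identity takes the form
\begin{equation}\label{Bog}
e=\tfrac12|Z|^2+\tfrac12\omega+O(|\chi|^2),\qquad\int\omega=2\pi N.
\end{equation}
The error is a smooth Hermitian form in $\chi$ that comes from the curvature of $\cT$. The gauge invariant section $m=\chi\bar v$ of $\cT$ satisfies
\begin{equation}\label{dm}
\na_+m=\psi_\chi\bar v+\chi\overline{\na_-v}.
\end{equation}
We define the \emph{dipole moments}
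\[
a_j(t)=\frac1{2\pi}\int_{\cU_j}\chi\overline{\na_-v},\qquad a=(a_1,\dots,a_N),\qquad b=(b_1,\dots,b_N).
\]
For the lump $[z:c]$ on the plane one has $\chi\overline{\na_-v}=2|c|^2c/(|z|^2+|c|^2)^2$, so its dipole moment is $c$.

The data of the second family are
\begin{equation}\label{lumpdata}
P(0)=\text{the graph of }\ \mu\sum_j\zeta_j\frac{b_j}z\in\cT,\qquad D_0\phi=(1-P)\Gamma_0\phi .
\end{equation}
For these data the components of $\dot\phi$ and $\psi$ along $\CC\phi$ are $O(|\chi|)$, and the orthogonal components are $0$ and $O(\mu)$. For the data \eqref{data} we have $\chi=\dot\phi=\psi=\beta=0$ and $E=O(1)$, and the energy concentrates at the zeros by \cite{HJS}. So for both families, at $t=0$ and as $\ep+\mu\to0$,
\begin{equation}\label{init}
e\rightharpoonup\pi\sum_j\delta_{x_j},\qquad\|Z\|+\|\chi\|\lesssim\ep+\mu|\log\mu|^{1/2},\qquad a=\mu b+o(\mu).
\end{equation}
Conservation of the energy of \eqref{Lag} gives $\int e\lesssim1$ on compact time intervals where $w$ is smooth.

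\subsection{Balance laws}
Our error densities are
\[
\varrho=(|\chi|+\ep)\sqrt e+|\chi|^2,\qquad\varrho'=|\chi||Z|+\ep\sqrt e+|\chi|^2\lesssim\varrho .
\]

\begin{lemma}\label{laws}
Let $U=\ip\chi{\gamma_+\na_-v}$. Up to terms that do not affect the field equations, $\cL=\cL_0+\cL_1$, where
\begin{align*}
\cL_0&=\tfrac12\big(|\dot\phi|^2-|\na\phi|^2+\ep^2|E|^2-\ep^2B^2-V^2\big)\\
&=\tfrac12\big(|\dot\phi|^2+\ep^2|E|^2-|\psi|^2-\beta^2\big)-\tfrac12\omega+O(|\chi|^2),\\
\cL_1&=U-2\ip\chi{\gamma_0\dot v}+\ip\chi{\gamma_-\psi_v}+\mathfrak q(\chi)+\ep\,\mathfrak l(V,\ep E,\ep B).
\end{align*}
Here $\mathfrak q$ is a Hermitian form and $\mathfrak l$ a linear form, with smooth coefficients depending only on $w$. Solutions satisfy
\begin{equation}\label{balance}
\p_t(e+e^1)+\dv(p+p^1)=g,\qquad\p_t(p+p^2)+\dv(S+S^1)=g',
\end{equation}
where $|p|\lesssim|Z|\sqrt e$, $|S|\lesssim e$, the terms $e^1,p^1,p^2,S^1,g,g'$ are $O(\varrho)$, and
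\begin{gather*}
\tr S=|\dot\phi|^2+\ep^2B^2-V^2,\qquad\tr S^1=U+O(\varrho'),\qquad e^1=-U+O(\varrho'),\\
\int g=-\int\ip\chi{(\na_0\gamma_+)\na_-v}+O\Big(\int\varrho'\Big).
\end{gather*}
\end{lemma}

\begin{proof}
Insert $D=\na+\Gamma$ in \eqref{Lag}, using the signature $(+,-,-)$. Since $\na^\nu\gamma_\nu=0$, the cross term is
\[
\ip{\Gamma^\nu\phi}{\na_\nu\phi}=\na_\nu\ip{\gamma^\nu v}\chi-2\ip\chi{\gamma^\nu\na_\nu v}.
\]
The last term is the sum of the first three terms of $\cL_1$. In $\frac12\ip{\Gamma^\nu\phi}{\Gamma_\nu\phi}$ substitute $|v|^2=1-2\ep V-|\chi|^2$. The curvatures of $L$ and $L_0$ differ by a fixed smooth form. These two observations account for $\mathfrak q$ and $\mathfrak l$.

Now vary the action by $\delta\phi=X^\nu\na_\nu\phi$ and $\delta\cA=\iota_Xd\cA$, for a space-time vector field $X$. The curvature $d\cA$ changes by its Lie derivative, and
\[
\delta(\na_\nu\phi)=(\p_\nu X^\sigma)\na_\sigma\phi+X^\sigma\na_\sigma\na_\nu\phi+X^\sigma R_{\nu\sigma}\chi,
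\]
where $R$ is the curvature of $\cT$. The terms with derivatives of $X$ give the usual stress tensor $(e,p,S)$ of $\cL_0$, and a tensor $(e^1,p^1,p^2,S^1)$ for $\cL_1$. The remaining terms come from $R$ and from derivatives of the coefficients of $\cL_1$, and give $g$ and $g'$.

Each term of $\cL_1$ is homogeneous in the time derivatives and in the space derivatives, so it contributes a multiple of itself to $e^1$ and to $\tr S^1$. For $U$ these multiples are $-1$ and $2-1=1$, and the other terms are $O(\varrho')$. Finally, the contribution of $R$ to $g$ is $\pm\sum_l\ip{\na_l\chi}{R_{0l}\chi}$. Write it in terms of $\na_\pm\chi$ and integrate the part containing $\na_-\chi$ by parts. Only $\na_+\chi=\psi_\chi$ then appears, so its integral is $O(\int\varrho')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $q\geq0$ be smooth and comparable to the squared distance from $\{x_1,\dots,x_N\}$, with $q=1$ if $N=0$. By hypothesis $|\gamma_+|+|\na_0\gamma_+|+|\na q|\lesssim\sqrt q$. Put
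\[
G=\int(1+q)(e+e^1)-\pi N+K(\|\chi\|^2+\ep).
\]
For a large constant $K$, \eqref{Bog}, Lemma \ref{laws} and the Cauchy-Schwarz inequality show that $G$ is comparable to $\|Z\|^2+\int qe+\|\chi\|^2+\ep$, and that $dG/dt\lesssim G$. Since $G(0)\to0$, we get $\|\chi\|\to0$ uniformly on $[0,t_1]$. As $|\phi|$ is bounded in $H^1$, also $\chi\to0$ in $L^4$. The claim follows from $|P-w|\lesssim|\chi||\phi|+\ep|V|$.
\end{proof}

The rest of the Main Theorem, and Theorem \ref{blowup}, rest on the following estimate. It is proved in sections 3 and 4.

\begin{theorem}[Growth of the Dipole Moments]\label{growth}
For every $\vartheta>0$ there is $t_0>0$ with the following property. If $\ep+\mu\leq t_0$, $0\leq t\leq t_0$, and the solution is smooth on $[0,t]$, then
\begin{equation}\label{est}
|a(t)-(\la(t)+\mu)b|<\vartheta\,(\la(t)+\ep+\mu).
\end{equation}
\end{theorem}

\section{Main Constructions}

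In this section and the next we assume $N\geq1$. We fix a sequence of solutions from either family, and sequences $0\leq t_*\leq T\to0$, such that each solution is smooth on $[0,t_*]$ and
\[
\ep+\mu\leq\la,\qquad\text{where}\quad\La=|\log T|,\quad\la=\la(T)=T^2/\La .
\]
The index of the sequence is suppressed. The symbols $\lesssim$, $O$ and $o$ refer to the tail of the sequence and are uniform in $t\in[0,t_*]$.

Let $\eta=\sup_t(\|Z\|+\|\chi\|)$. We have $\int\varrho\lesssim\|\chi\|+\ep$, and \eqref{Bog}, \eqref{init} and \eqref{balance} give
\begin{equation}\label{crude}
\|\chi\|\lesssim\la\sqrt\La+T\eta,\qquad\|Z\|^2\lesssim\la^2\La+\sup_t\int\varrho .
\end{equation}
It follows that $\eta\lesssim T$ and $\|\chi\|\lesssim T^2$. Testing the first law in \eqref{balance} against fixed functions shows that $e\rightharpoonup\pi\sum\delta_{x_j}$, uniformly in $t$. Our first aim is to improve $\eta^2\lesssim T^2$ to $\eta^2\lesssim\la$.

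\subsection{The necks}

\begin{lemma}\label{circle}
Consider a circle of radius $r\geq\ep$ in $\cU_j$. Let $\Omega$ be the integral of $\omega$ over its interior, and put $y=r\oint e$ and $h^2=r\oint(|\psi|^2+|\chi|^2)$. If $v$ has no zero on the circle, then
\begin{equation}\label{circ1}
\Omega=2\pi\deg v+\oint\big(\alpha_\chi+(1-|v|^{-2})\alpha_v\big).
\end{equation}
If $y+h^2$ is smaller than a fixed constant, then
\begin{equation}\label{circ2}
\dist(\Omega,2\pi\mathbb Z)\leq y+C(\sqrt y+\ep/r)y+Ch(\sqrt y+h).
\end{equation}
\end{lemma}

\begin{proof}
We have $\Omega=\oint(\cA+\alpha)$ and $\cA=d\arg v-|v|^{-2}\alpha_v$, which gives \eqref{circ1}.

For \eqref{circ2}, trivialize $\cT$ in a radial gauge about the center and drop its connection form. This changes $\na\phi$ by $O(r|\chi|)$ and $\Omega$ by $O(h^2)$. Put $y_1=\sqrt y+h$. On the circle $|\phi|=1+O(y_1)$, because $|\phi|$ oscillates by $O(y_1)$ and $(1-|\phi|^2)^2$ has mean $O(\ep^2y/r^2)$. The point $[\phi]\in\pk$ also oscillates by $O(y_1)$. After a constant unitary transformation of $\CC^k$, which does not change $\Omega$, we may assume that $|\chi|\lesssim y_1$ and $|v|=1+O(y_1)$.

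Let $\tilde m=\chi\bar v/|v|$, and let a prime denote the covariant derivative in arc length. The integrand in \eqref{circ1} equals $\ip{i\tilde m}{d\tilde m}-2\ep V|v|^{-2}\alpha_v$. The second term contributes $O(\ep y_1^2/r)$. By Wirtinger's inequality the first contributes at most
\[
r\oint|\tilde m'|^2\leq(1+Cy_1)\,r\oint|\phi'|^2
\]
in absolute value. The norms of the radial and tangential derivatives of $\phi$ differ by at most $|\psi|$. Hence $r\oint|\phi'|^2\leq y+Chy_1$, and \eqref{circ2} follows.
\end{proof}

Fix a small constant $\delta_1>0$. At each time let $\ell$ be the least number $\geq\la$ such that every $\cU_j$ contains a disc $B_\ell(\xi_j)$ on which $e$ has integral at least $\pi-\delta_1$. Then $\ell\to0$ and $\xi_j\to0$. Put
\[
\Omega_j(r)=\int_{B_r(\xi_j)}\omega,\qquad M(r)=\ell/r+T\La .
\]

\begin{lemma}[Decay in the Necks]\label{neck}
For $\ell\leq r\leq r_0$ and $R\geq1$,
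\begin{gather}
\int_{\Sigma\setminus\bigcup B_r(\xi_j)}e+\sum_j|\Omega_j(r)-2\pi|\lesssim(\ell/r+\eta)^2,\label{n1}\\
r^{-1/3}\|\chi\|_{L^6(B_{2r}(\xi_j)\setminus B_r(\xi_j))}\lesssim M(r),\qquad\ell^{-1/3}\|\chi\|_{L^6(B_\ell(\xi_j))}\lesssim1,\label{n2}\\
\int_{\Sigma\setminus\bigcup B_{R\ell}(\xi_j)}\varrho\lesssim\ell/R+o(\ell),\qquad\int\varrho\lesssim\ell,\qquad\int\varrho'=o(\la).\label{n3}
\end{gather}
\end{lemma}

\begin{proof}
Let $Y(r)^2$ be $\eta^2$ plus the integral in \eqref{n1}. Let $y$ and $h^2$ be the sums over $j$ of the quantities in Lemma \ref{circle}. Then $y=-2rYY'$ and $\int h^2\,dr/r\lesssim\eta^2$. Both $Y^2$ and $|\Omega_j-2\pi|$ are $O(\delta_1)$, and by \eqref{Bog}
\[
2Y^2\leq\sum_j|\Omega_j-2\pi|+C\eta^2 .
\]
We claim that $y\geq2Y^2-C(Y+\ep/r)Y^2-C(h+\eta)Y$. This is trivial if $y\geq2Y^2$ or $h\geq Y$. Otherwise $y+h^2$ is small and \eqref{circ2} gives it. Hence
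\begin{equation}\label{ode}
(rY)'\leq C(Y+\ep/r)Y+C(h+\eta).
\end{equation}
If $\delta_1$ is small and $r/\ell$ is large, then $C(Y+\ep/r)\leq\frac14$. So $(r^{3/4}Y)'\lesssim r^{-1/4}(h+\eta)$, and $Y\lesssim(\ell/r)^{3/4}+\eta$. Inserting this in \eqref{ode} and integrating gives $rY\lesssim\ell+r\eta$. To bound $\Omega_j(r)-2\pi$ for large $r/\ell$, apply \eqref{circ2} at a radius in $[r,2r]$ where $y+h^2\lesssim Y(r)^2$, and use $|\omega|\lesssim e+|\chi|^2$. For bounded $r/\ell$, \eqref{n1} is trivial.

By Poincar\'e's inequality, the means of $|\chi|$ on adjacent dyadic annuli of radius about $r$ differ by $O(\ell/r+\eta)$. The mean at radius $r_0$ is $O(\eta)$, and there are $O(\La)$ annuli. Summation and Sobolev's inequality give \eqref{n2}.

On such an annulus $|\chi|\sqrt e$ has integral $O(\ell M(r)+\eta\|\chi\|)$. Summing, and using $\eta\|\chi\|\lesssim T^3$ and $\int\sqrt e\to0$, we obtain \eqref{n3}.
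\end{proof}

Fix a small constant $\delta_0$ and a large constant $R_0$. We call a circle about $\xi_j$ of radius $r\in[R_0\ell,r_0]$ \emph{good} if $r\oint e+r^{-1}\oint|\chi|^2\leq\delta_0$. On a good circle $|\chi|$ and $|\phi|-1$ are uniformly small, and so is the integral in \eqref{circ1}. By Lemma \ref{neck},
\begin{equation}\label{good}
\begin{gathered}
\text{on a good circle $|v|\geq\tfrac12$ and $\deg v=1$,}\\
\text{and the bad radii in $[r,2r]$ have measure $O(rM(r)^2)$.}
\end{gathered}
\end{equation}

\subsection{The size and position of the bubbles}
By \eqref{n3}, $|a|\lesssim\ell$.

\begin{lemma}\label{bubble}
Consider a sequence of times along which $\ep/\ell\to0$ and $a_j/\ell\to c_j$ for every $j$. Along a subsequence, $P(\xi_j+\ell z)$ converges in $L^2_{loc}$ to the constant $w_0(x_j)$ if $c_j=0$, and to a lump $[z-\xi:c_j]$ if $c_j\neq0$. In the second case the rescaled measure $e$ converges to the energy density of the lump, and $\int_{\cU_j}(V^2+\ep^2B^2)\to0$. If $\ell/\la\to\infty$, then some $c_j$ is nonzero.
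\end{lemma}

\begin{proof}
Rescale, and express $P$ in the trivialization of $\CC\oplus\cT$. The connection form of $\cT$ disappears in the limit. We have $|\phi|\to1$ in every $L^q_{loc}$ with $q<\infty$, and $P$ is bounded in $W^{1,3/2}_{loc}$. So a subsequence converges in every $L^q_{loc}$ to a map $Q:\CC\to\pk$. The identity
\begin{equation}\label{lsc}
(|\phi|^2-P)\na P=(|\phi|^2-P)(\na\phi)\phi^*
\end{equation}
shows that $(1-Q)\p_+Q=0$. It also shows that the energy of $Q$ on any open set is at most the lower limit of $\frac12\int|\na\phi|^2$ on that set. Thus $Q$ is weakly harmonic, hence smooth \cite{He}, and so it is a rational map with energy at most $\pi$. By \eqref{n2}, $Q(\infty)=w_0(x_j)$. Therefore $Q=[z-\xi:c]$, where $c=0$ stands for the constant map.

The section $m$ is a block of $P$, so it converges to $c\,\overline{(z-\xi)}/(|z-\xi|^2+|c|^2)$. Integrate \eqref{dm} against a cutoff function at radius $R\ell$, use \eqref{n3}, and let $R\to\infty$. This gives $c=c_j$. If $c\neq0$, the Dirichlet energy of $Q$ accounts for all of $\lim\int_{\cU_j}e=\pi$, and the two further assertions follow.

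Suppose that $\ell/\la\to\infty$. By the minimality of $\ell$, for some $j$ no disc of radius $\ell/2$ in $\cU_j$ has energy $\geq\pi-\delta_1$. Assume that $c_j=0$. Then $\chi\to0$ in $L^2_{loc}$ after rescaling. Around any given point we can choose radii in $(\frac14,\frac12)$ for which $\oint e$ is bounded and $\oint|\chi|^2\to0$. On these circles $|\chi|\to0$ and $|v|\to1$ uniformly. By \eqref{circ1} and \eqref{Bog} the enclosed energy approaches $\pi\mathbb Z$, so it tends to $0$. Finitely many such discs cover the unit disc, whose energy is at least $\pi-\delta_1$. This is a contradiction.
\end{proof}

The last assertion implies that
\begin{equation}\label{ell}
\ell\lesssim\la+|a|\lesssim\la+\|\chi\|\lesssim T^2 .
\end{equation}

\begin{lemma}\label{tail}
For $0<\delta<1$,
\[
\Big\|m-\frac{a_j}{z-\xi_j}\Big\|_{L^2(\ell<|z-\xi_j|<\delta T)}\lesssim\delta^{2/3}(\la\sqrt\La+T\eta)+\ell .
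\]
\end{lemma}

\begin{proof}
Move the origin to $\xi_j$. Let $\zeta_0$ be a standard cutoff function equal to $1$ on $B_T$ and supported in $B_{2T}$. By \eqref{dm},
\[
\zeta_0m=\frac1{2\pi z}*\big(G+\zeta_0\chi\overline{\na_-v}\big),\qquad|G|\lesssim(|\psi|+|\chi|/T)|v|\,1_{B_{2T}}.
\]
Sobolev's inequality gives $\|v\|_{L^6(B_{2T})}\lesssim T^{1/3}$, so $\|G\|_{L^{3/2}}\lesssim T^{1/3}(\eta+\|\chi\|/T)$. Convolution with $1/z$ maps $L^{3/2}$ to $L^6$. Hence $G$ contributes $O(\delta^{2/3}(T\eta+\|\chi\|))$ in $L^2(B_{\delta T})$, which is admissible by \eqref{crude}.

Cut $\zeta_0\chi\overline{\na_-v}$ into pieces $G_r$, supported on $B_\ell$ and on dyadic annuli of radii $r\in[\ell,2T]$. By Lemma \ref{neck}, $\|G_r\|_{L^{3/2}}\lesssim r^{1/3}M(r)^2$. Use the $L^6$ bound on $B_{4r}$, and the bound $|\frac1{z-z'}-\frac1z|\lesssim r/|z|^2$ outside it. This gives
\[
\Big\|\frac1z*G_r-\frac1z\int G_r\Big\|_{L^2(|z|>\ell)}\lesssim rM(r)^2\sqrt{\log(4r/\ell)} .
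\]
The sum over $r$ is $O(\ell+T^3\La^3)=O(\ell)$. Finally, $\sum_r\int G_r=2\pi a_j+O(T^3)$ by \eqref{n1} and \eqref{ell}.
\end{proof}

\begin{proposition}[A Priori Bounds]\label{apriori}
We have $\ell+|a|+|\xi_j|+\eta^2\lesssim\la$ and $\|\chi\|\lesssim\la\sqrt\La$. Moreover, let $q$ be $\operatorname{Re}z$ or $\operatorname{Im}z$, multiplied by a fixed cutoff function supported in $\cU_j$ and equal to $1$ near $x_j$. Then
\begin{equation}\label{center}
\int qe=O(\ep+\mu)+o(\la).
\end{equation}
\end{proposition}

\begin{proof}
Where $|\phi|>2$ we have $|\phi|^2\lesssim\ep|V|$. Hence $\|m\|\lesssim\|\chi\|+\ep$. Since $\log(T/\ell)\gtrsim\La$, Lemma \ref{tail} with $\delta=\frac12$ gives $|a|\lesssim\la+\eta\sqrt\la+\ell/\sqrt\La$. By \eqref{ell}, $\ell\lesssim\la+\eta\sqrt\la$. On the other hand $\eta^2\lesssim\sup_t\ell$, by \eqref{crude} and \eqref{n3}. This proves the bounds on $\eta$, $\ell$, $a$ and $\|\chi\|$. By \eqref{n1} it follows that
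\begin{equation}\label{first}
\int_{\cU_j}|z-\xi_j|\,e\lesssim\la .
\end{equation}

At $t=0$ we have $\int_{\cU_j}|z|e\lesssim\ep+\mu$. For the data \eqref{lumpdata} this is explicit. For the data \eqref{data}, apply what has been proved with $t_*=0$ and $\la=\ep$. By \eqref{good} a circle of radius $O(\ep)$ about $\xi_j$ encloses a zero of $v$, which must be $x_j$. Then \eqref{first} gives the claim.

Since $|\Hess q|\lesssim|z|$, the second law in \eqref{balance}, together with \eqref{init} and \eqref{first}, gives $\int\na q\cdot p=O(\la\sqrt\La+T\sup_t|\xi_j|)$. By \eqref{n3}, $\int|q|\varrho=o(\la)$. The first law now gives
\[
\int qe=O(\ep+\mu)+o(\la)+O\big(T^2\sup_t|\xi_j|\big).
\]
The left hand side is $(\pi+o(1))q(\xi_j)+O(\la)$, by \eqref{first}. Hence $|\xi_j|\lesssim\la$, and \eqref{center} follows.
\end{proof}

The minimality of $\ell$ was not used in Lemma \ref{neck}, in \eqref{good}, or in the convergence statements of Lemma \ref{bubble}. Lemma \ref{tail} used it only through $\ell\lesssim T^2$. From now on we apply these results with $\xi_j=0$ and with $\ell$ a fixed multiple of $\la$. We write $r=|z|$.

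\subsection{The amplitudes}
Almost all the kinetic energy will lie in the necks
\[
\cN_j=\{\la\La<r<T/\La\}\subset\cU_j .
\]
By \eqref{n2} and the identity $|v|^2=1-2\ep V-|\chi|^2$,
\begin{equation}\label{logs}
\int_{\cN_j}\frac1{r^2}\sim\int_{\cN_j}\frac{|v|^2}{r^2}\sim2\pi\La,\qquad\int_{\cN_j}\frac{|\chi|^2}{r^2}\to0 .
\end{equation}
Let $\tau=t/T$. From now on a prime on a function of time denotes $d/d\tau$. Define
\[
A_j(\tau)=\frac1{2\pi T^2}\int_{\cN_j}\frac m{\bar z}.
\]
Write $\dot\phi=\dot\phi_\parallel+\dot\phi_\perp$, where $\dot\phi_\parallel$ is the projection onto the real line $\mathbb R\phi$.

For each small $\delta>0$ we fix a cutoff function $\zeta$. It is the square of a smooth function of $r/T$ with values in $[0,1]$, and for some $\delta'\in(0,\delta)$ it satisfies
\begin{equation}\label{cutoff}
\zeta=1\text{ on }B_{\delta'T},\qquad\zeta=0\text{ off }B_{\delta T},\qquad r|\p_r\zeta|+r^2|\p_r^2\zeta|\leq\frac\delta{\log(T/r)} .
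\end{equation}
Such a function exists because $\int_0dr/(r|\log r|)$ diverges. Constants are independent of $\delta$, and the limit along the sequence is always taken before $\delta\to0$. In particular $\zeta=1$ on $\cN_j$, and by \eqref{n1} the integral of $e$ over $\cU_j\setminus B_{\delta'T}$ is $O(\la)$.

\begin{lemma}\label{ampl}
We have $A_j=a_j/\la+o(1)$, and
\begin{gather}
A_j'=\frac1{2\pi T}\int_{\cN_j}\frac{\dot\chi\bar v}{\bar z}+o(1),\qquad2\pi\la|A_j'|^2\leq\int_{\cN_j}|\dot\phi_\perp|^2+o(\la),\label{kin}\\
\big\|\chi-1_{\cN_j}a_jv/z\big\|_{L^2(B_{\delta T})}\lesssim\delta^{2/3}\la\sqrt\La,\label{chi}\\
\int\tfrac12\zeta r^2e=\pi\La|a_j|^2+O(\delta^{2/3}\la^2\La).\label{second}
\end{gather}
\end{lemma}

\begin{proof}
Since $\delta$ is arbitrary in Lemma \ref{tail}, $\|m-a_j/z\|_{L^2(\cN_j)}=o(\la\sqrt\La)$. With \eqref{logs} this gives the first assertion.

Next, $\p_tm=\dot\chi\bar v+\chi\overline{\dot v}+O(|m|)$. The term $\chi\overline{\dot v}$ is bounded by $|\chi||\dot\phi|$, and so is the contribution of $\dot\phi_\parallel$ to $\dot\chi\bar v$. So \eqref{kin} follows from \eqref{logs} and the Cauchy-Schwarz inequality.

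For \eqref{chi}, write $\chi=mv+(1-|v|^2)\chi$. The core $r\leq\ell$ and the set $\{|\phi|>2\}$ contribute $O(\la)$. Elsewhere $|(1-|v|^2)\chi|\lesssim|\chi|^2+\ep|V|$, which has norm $O(\la)$ by \eqref{n2}, and Lemma \ref{tail} applies to $mv$. The norm of $a_j/z$ on $\{\ell<r<T\}\setminus\cN_j$ is only $O(\la\sqrt{\log\La})$.

For \eqref{second}, put $q=\frac12\zeta r^2$. By \eqref{Bog},
\[
\int qe=-\frac12\int_0^T\p_rq\,(\Omega_j(r)-2\pi)\,dr+O(\delta^2\la^2\La).
\]
We claim that replacing $\Omega_j-2\pi$ by $\oint\alpha_\chi$ costs $O(\la^2)$. This is clear for $r\leq R_0\ell$. Consider a dyadic range of larger radii, of size about $r$, and write $M=M(r)$. On good circles, \eqref{circ1} bounds the difference by $C\oint(|\chi|^2+\ep|V|)\sqrt e$, which contributes $O(r^2M^3+\ep rM^2)$. The bad circles fill an area $O(r^2M^2)$. There $\Omega_j-2\pi$ contributes $O(r^2M^4)$ by \eqref{n1}, and $\oint\alpha_\chi$ contributes $O(r^2M^{8/3})$ by \eqref{n2} and H\"older's inequality. The sum of all these terms over $\ell\leq r\leq T$ is $O(\la^2)$, as claimed.

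The identity $\chi^*\psi_\chi=\frac12\p_+|\chi|^2+i(\alpha_\chi)_+$ shows that the tangential component of $\alpha_\chi$ is $\frac12\p_r|\chi|^2+O(|\chi||\psi|)$. After an integration by parts we obtain
\[
\int qe=\frac14\int(\Delta q)|\chi|^2+O(\delta\la^2\La)=\frac12\int\zeta|\chi|^2+O(\delta\la^2\La).
\]
Now use \eqref{chi} and \eqref{logs}.
\end{proof}

\section{Inflation of the Vortices}

Put $A=(A_1,\dots,A_N)$ and
\[
W=\frac1{2\la}\Big(\|Z\|^2-\sum_j\int_{\cN_j}|\dot\phi_\perp|^2\Big)\geq0 .
\]
The functions $A$ are uniformly Lipschitz in $\tau$, and the functions $W$ are uniformly bounded. We pass to a subsequence along which $t_*/T\to\tau_*$, $\ep/\la\to\kappa$ and $\mu/\la\to\mu_*$. Suppose for now that $\tau_*>0$. We may assume that $A\to\sA$ uniformly, and that $A'\to\sA'$ and $W\to\sW$ weakly$^*$ on $(0,\tau_*)$.

By \eqref{n3}, the part of $\int U$ near $x_j$ is $4\pi\ip{b_j}{a_j}+o(\la)$ and the rest is $o(\la)$. By \eqref{Bog} and Lemma \ref{laws}, $\frac12\|Z\|^2-\int U$ is constant up to $o(\la)$. With \eqref{init} and \eqref{kin} this gives
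\begin{equation}\label{energy}
\pi|\sA'|^2+\sW\leq4\pi\ip b{\sA-\sA(0)},\qquad\sA(0)=\mu_*b .
\end{equation}
This bounds the growth from above. To force growth we need an equation of motion. We derive one in each of the cases $\kappa>0$ and $\kappa=0$ by varying the action. Throughout, $\theta=\theta(\tau)$ is a test function on $(0,\tau_*)$.

\subsection{Complex gauge variations}
For $\ep>0$, let $\cK=|\phi|^2-\ep^2\Delta$ be the linearized Kazdan-Warner operator on real functions. Let $\|f\|_\cK^2=\int f\cK f$, and let $\|\cdot\|_*$ be the dual norm. No pointwise bound on $\phi$ is available, and the next lemma needs none.

\begin{lemma}\label{KW}
We have $\|f\|\lesssim\|f\|_\cK$, and hence $\|G\|_*\lesssim\|G/(1+|\phi|)\|$. There is $c_0>0$ such that, if $\cK f=G$ and $\varpi>0$ satisfies $\ep|\na\varpi|\leq c_0\varpi$, then
\[
\|\varpi f\|_\cK\leq2\|\varpi G\|_*,\qquad|f(x)|\lesssim\ep^{-1}\big\|\exp(-c_0\dist(x,\cdot)/\ep)\,G\big\| .
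\]
\end{lemma}

\begin{proof}
The set $\{|\phi|<\frac12\}$ has area $O(\ep^2)$. So Poincar\'e's inequality on discs of radius $C\ep$ gives the first assertion. The weighted bound follows from
\[
\|\varpi f\|_\cK^2=\int\varpi^2fG+\ep^2\int|\na\varpi|^2f^2 .
\]
Finally $-\ep^2\Delta|f|\leq|G|$, so $\ep|f(x)|\lesssim\|f\|_{L^2(B_\ep(x))}+\|G\|_{L^2(B_\ep(x))}$. Apply the weighted bound with the exponential weight.
\end{proof}

A real function $f$ generates the variation $\delta\phi=f\phi$, $\delta\cA_+=-i\p_+f$, $\delta\cA_0=0$. Under it
\[
\delta\psi=f\psi,\qquad\delta\beta=\cK f/\ep,\qquad\delta\dot\phi=f\dot\phi+\dot f\phi,\qquad\delta E_+=-i\p_+\dot f .
\]
Since $\dot B=*dE$, we have
\[
\Pi(f):=\int\big(f\ip\phi{\dot\phi}+\ep^2\ip{E_+}{-i\p_+f}\big)=\ep\int f\dot\beta,\qquad|\Pi(f)|\leq\|Z\|\,\|f\|_\cK .
\]
The variation generated by $\theta f$ changes $\int\cL_0$ by
\begin{equation}\label{var}
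\theta\int\Big(f\big(|\dot\phi|^2-|\psi|^2+O(|\chi|^2)\big)-\frac{\beta\,\cK f}\ep\Big)+\theta\,\Pi(\dot f)+\frac{\theta'}T\Pi(f).
\end{equation}

\subsection{The vortex regime}

\begin{proposition}\label{vortexregime}
If $\kappa>0$, then $|\sA''-2b|\leq C\sW$ on $(0,\tau_*)$, for some constant $C$.
\end{proposition}

\begin{proof}
Here $\ep$ is comparable to $\la$, and constants may depend on $\kappa$. Fix $j$, one cutoff function $\zeta$ as in \eqref{cutoff}, and a large constant $R$. Put
\[
d=\dist(\cdot,x_j)+R\ep,\qquad\eta_*^2=\int\frac\ep d|Z|^2 .
\]
Since $\ep/d\to0$ on the necks, $\eta_*^2/\ep\lesssim W+o(1)$.

\emph{Step 1: dividing $v$ by its zero.} We construct a section $\sigma$ of $L_0$ over $B_T$, smooth in space and time, such that on $B_T$
\begin{equation}\label{sigma}
\begin{gathered}
|\sigma|\lesssim(1+|v|)/d,\qquad\|\zeta\sigma-1_{\cN_j}v/z\|=o(\sqrt\La),\\
\|d^{1/2}\dot\sigma\|+\|d^{1/2}\na_+\sigma\|\lesssim\eta_*/\sqrt\ep .
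\end{gathered}
\end{equation}
Rescale space and time so that $\ep=1$. On $B_{4R}$ solve $\Delta H=B$ with zero boundary values. Choose the gauge in which $\cA_+=i\p_+H$ and $\cA_0$ has mean zero. The two terms of $E_+=i\p_+\dot H-\p_+\cA_0$ are orthogonal in $L^2$. Hence, on $B_{4R}$,
\[
\|H\|_{H^2}+\|v\|_{H^1}\lesssim1,\qquad\|\dot H\|_{H^1}+\|\cA_0\|_{H^1}\lesssim\eta_* .
\]
The function $F=\exp(H)v$ satisfies $\p_+F=\exp(H)\psi_v$ and $\|\p_tF\|_{L^2(B_{4R})}\lesssim\eta_*$. Take $\zeta_1\in C_c^\infty(B_{4R})$ equal to $1$ on $B_{3R}$, and set
\[
F_0=\frac1{2\pi z}*(F\p_+\zeta_1)=\zeta_1F-\frac1{2\pi z}*(\zeta_1\p_+F).
\]
Then $F_0$ is holomorphic on $B_{3R}$, and $\|F-F_0\|_{H^1(B_{3R})}\lesssim\eta_*\to0$. On compact subsets of $B_{3R}$ we have $|F_0|\lesssim1$ and $|\p_tF_0|\lesssim\eta_*$.

By \eqref{good}, each of the ranges $(R/4,R/2)$ and $(R,2R)$ contains the radius of a good circle on which $F-F_0$ is uniformly small. On these two circles $F_0$ has degree one and is bounded away from zero. So $F_0$ has exactly one zero $\xi$ inside the larger circle, and $|\xi|<R/2$. The minimum principle for $F_0/(z-\xi)$ gives $|\p_zF_0(\xi)|\gtrsim1$. Thus $\xi$ is smooth in time, and $|\dot\xi|\lesssim\eta_*$.

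Take $\zeta_2\in C_c^\infty(B_{2R})$ equal to $1$ on $B_R$, and define
\[
\sigma=\frac{\zeta_2\exp(-H)F_0+(1-\zeta_2)v}{z-\xi}.
\]
On $B_{2R}$, the bounds above show that $\dot\sigma$ and $\na_+\sigma$ are $O(\eta_*)$ in $L^2$. Outside $B_{2R}$,
\[
\na_+\sigma=\frac{\psi_v}{z-\xi},\qquad\dot\sigma=\frac{\dot v}{z-\xi}+\frac{\dot\xi\,v}{(z-\xi)^2}.
\]
Returning to the original variables, in the denominator as well, we obtain \eqref{sigma}. The second bound there is in fact $O(\sqrt{\log\La})$.

\emph{Step 2: the variation.} Fix a unit vector $c\in\CC^{k-1}$, and solve $\cK f=-\ip\chi{\zeta\sigma c}$. By Lemma \ref{KW}, \eqref{sigma} and \eqref{n2},
\[
|f|\lesssim1/d,\qquad\|f\|_\cK\lesssim\|\chi/d\|\lesssim1 .
\]
Differentiating the equation gives $\cK\dot f=-2f\ip\phi{\dot\phi}-\ip{\dot\chi}{\zeta\sigma c}-\ip\chi{\zeta\na_0(\sigma c)}$. Since $\na_\nu c=O(T)$ on $B_T$, we get
\[
\|d^{1/2}\dot f\|_\cK\lesssim\eta_*/\sqrt\ep+o(1).
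\]
We vary the fields by $\delta\chi=\theta\zeta\sigma c$, together with the variation generated by $\theta f$. The choice of $f$ makes $\delta\beta=0$. By \eqref{var}, $\int\cL_0$ changes by
\begin{multline*}
\theta\int\Big(f(|\dot\phi|^2-|\psi|^2)+\ip{\dot\chi}{\na_0(\zeta\sigma c)}-\ip{\psi_\chi}{\na_+(\zeta\sigma c)}\Big)+\theta\,\Pi(\dot f)\\
+\frac{\theta'}T\Big(\Pi(f)+\int\ip{\dot\chi}{\zeta\sigma c}\Big)+o(1).
\end{multline*}
In the first line, the terms with derivatives of $\zeta$ or $c$ are $o(1)$, because $\|Z\|/T\to0$. In the others we put the weight $d^{-1/2}$ on $Z$ and the weight $d^{1/2}$ on the remaining factor, and obtain $O(|\theta|\eta_*^2/\ep)+o(1)$. By \eqref{sigma} and \eqref{kin}, the second line is $2\pi\theta'\ip{A_j'}c+o(1)$.

For $\cL_1$ we use \eqref{dm} to write
\[
\int U=-\int\ip m{\na_-\gamma_+}-\int\ip{\psi_\chi}{\gamma_+v}.
\]
The variation of $m$ is $o(1)$ in $L^1$. In the variation of the last integral, the terms containing $f$, $\na_+\sigma$ or $\na_+c$ are $O(\sqrt T)$. There remains
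\[
-\theta\int\ip{(\p_+\zeta)\sigma\bar v\,c}{\gamma_+}=4\pi\theta\ip{b_j}c+o(1),
\]
since $\int\p_+\zeta/z=-2\pi$ and $|v|^2\to1$ in the mean on $B_T$.

The next three terms of $\cL_1$ change by
\[
O\big(\sqrt\La\,\eta+\|\chi\|\,\|\p_t(\theta f)\|_\cK\big)=O(T).
\]
Since $\delta V=\ep\,\delta B$, the last term of $\cL_1$ contributes $O(\ep^2)$ after integration by parts in space and time.

The action is stationary. Integrating in $\tau$ and passing to the limit, we find
\[
\Big|\int_0^{\tau_*}\big(\theta'\ip{\sA_j'}c+2\theta\ip{b_j}c\big)\,d\tau\Big|\leq C\int_0^{\tau_*}|\theta|\,\sW\,d\tau,
\]
with $C$ independent of $\theta$ and $c$.
\end{proof}

\subsection{The lump regime}

\begin{proposition}\label{lumpregime}
Suppose that $\kappa=0$. On any interval where $\sA_j\neq0$ we have, as distributions,
\begin{equation}\label{central}
\ip{\sA_j''-2b_j}{J\sA_j}=0\quad\text{for all }J\in\mathfrak u(k-1),\qquad\ip{\sA_j''-2b_j}{\sA_j}\geq0 .
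\end{equation}
\end{proposition}

The products make sense because $\sA_j$ is Lipschitz. The proposition says that the unknown part of the force is central and repulsive.

\begin{proof}
Take $\theta\geq0$ supported in the interval. Constants may depend on $\theta$.

\emph{Step 1: rotations.} We vary by $\delta\chi=\theta\zeta J\chi$, which preserves $|\phi|$. Since $\na_\nu J=O(T)$ on $B_T$, the integral $\int\cL$ changes by
\[
\frac{\theta'}T\int\zeta\ip{\dot\chi}{J\chi}-\theta\int\na\zeta\cdot\ip{\na\chi}{J\chi}+4\pi\theta\ip{b_j}{Ja_j}+o(\la).
\]
By \eqref{chi} and \eqref{kin}, the first term is $2\pi\la\theta'\ip{A_j'}{JA_j}+O(\delta^{2/3}\la)$. By \eqref{cutoff} and Hardy's inequality in the variable $\log(T/r)$,
\[
\big\||\na\zeta|\chi\big\|\lesssim\delta\big(\|\na\chi\|_{L^2(\delta'T<r<T)}+\|\chi\|/T\big)\lesssim\delta\sqrt\la .
\]
So the second term is $O(\delta\la)$. Divide by $\la$, integrate in $\tau$, pass to the limit, and let $\delta\to0$. This gives the equality in \eqref{central}.

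\emph{Step 2: the virial identity.} Let $q=\frac12\zeta r^2$. Its Hessian is $\zeta$ times the metric, up to an error $O(r^2)$ and an error $O(\delta)$ supported in $r\geq\delta'T$. By \eqref{n1}, $\int_{B_T}r^2e\lesssim\la^2\La$. Test the two laws \eqref{balance} against $\theta'q$ and $\theta\na q$, and eliminate $p$. Using Lemma \ref{laws} and \eqref{second}, we get
\begin{multline}\label{virial}
\pi\la\int_0^{\tau_*}\theta''|A_j|^2\,d\tau\\
=\int_0^{\tau_*}\theta\Big(\int\zeta\big(|\dot\phi|^2+\ep^2B^2-V^2\big)+4\pi\la\ip{b_j}{A_j}\Big)d\tau+O(\delta^{2/3}\la).
\end{multline}
The term $\ep^2B^2-V^2=\beta(\beta+2V)$ is only linear in $Z$, and we cannot bound its integral by $O(\la)$ at a fixed time. We claim that nevertheless
\begin{equation}\label{claim}
\int_0^{\tau_*}\theta\int\zeta\big(|\dot\phi_\parallel|^2+\ep^2B^2-V^2\big)\,d\tau\geq-o(\la).
\end{equation}
Given this, \eqref{virial}, \eqref{kin} and weak lower semicontinuity yield
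\[
\tfrac12(|\sA_j|^2)''\geq|\sA_j'|^2+2\ip{b_j}{\sA_j},
\]
which is the inequality in \eqref{central}.

\emph{Step 3: proof of \eqref{claim}.} For $\ep=0$ there is nothing to prove. For $\ep>0$ solve
\[
\cK f=\ep\zeta(\beta+2V).
\]
Since $\kappa=0$ and $\sA_j\neq0$, Lemma \ref{bubble} gives $\|\zeta(\beta+2V)\|\to0$, uniformly on the support of $\theta$. By Lemma \ref{KW}, $\|f\|_{L^\infty}\to0$ and $\|f\|_\cK\lesssim\ep=o(\la)$.

Apply the variation generated by $\theta f$. In the variation of $\cL_1$, every derivative of $\theta f$ is multiplied by a smooth coefficient and by $m$ or $\ep^2$. After integration by parts in space and time, the integrand is therefore $O(|f|(1+|\phi|)(1+|\phi|+\sqrt e))$, and its integral is $O(\|f\|_\cK)=o(\la)$. Also $\Pi(f)/T=o(\la)$. So \eqref{var} gives
\begin{equation}\label{avg}
\int_0^{\tau_*}\theta\int\zeta(\ep^2B^2-V^2)\,d\tau=\int_0^{\tau_*}\theta\,\Pi(\dot f)\,d\tau+o(\la).
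\end{equation}
Put $G=\ep\dot\beta$ and $G_1=\ip\phi{\dot\phi}=-\ep\dot V$. Then $\|G\|_*,\|G_1\|_*\leq\|Z\|$, and $\cK\dot f=\zeta(G-2G_1)-2fG_1$. Hence
\[
\Pi(\dot f)=\int G\,\cK^{-1}\big(\zeta(G-2G_1)\big)+o(\la).
\]
The commutator of $\cK$ and $\sqrt\zeta$ has norm $O(\ep\|\na\sqrt\zeta\|_{L^\infty})=o(1)$ from $\|\cdot\|_\cK$ to $\|\cdot\|_*$. We may therefore move one factor $\sqrt\zeta$ across $\cK^{-1}$ and complete the square:
\[
\Pi(\dot f)=\|\sqrt\zeta(G-G_1)\|_*^2-\|\sqrt\zeta\,G_1\|_*^2+o(\la)\geq-\int\zeta|\dot\phi_\parallel|^2-o(\la).
\]
The last inequality uses $|G_1|=|\phi||\dot\phi_\parallel|$ and $\||\phi|f\|\leq\|f\|_\cK$. Together with \eqref{avg}, this proves \eqref{claim}.
\end{proof}

\subsection{The continuity argument}

\begin{proof}[Proof of Theorem \ref{growth}]
We may assume that $\vartheta$ is smaller than every nonzero $|b_j|$. By \eqref{init}, \eqref{est} holds at $t=0$ when $\ep+\mu$ is small. If the theorem fails, there is a sequence of solutions with $\ep+\mu\to0$ for which equality in \eqref{est} first occurs at times $t_*\to0$. Define $T$ by $\la(T)=\max(\la(t_*),\ep+\mu)$, and pass to a subsequence as above. We have $\la(\tau T)/\la\to\tau^2$ uniformly on $[0,1]$. So the equality at $t_*$ gives
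\begin{equation}\label{contra}
\liminf\big|A(t_*/T)-(\tau_*^2+\mu_*)b\big|\geq\vartheta .
\end{equation}
If $\tau_*=0$, this contradicts the Lipschitz bound on $A$, since $A(0)\to\mu_*b$. Let $\tau_*>0$. We show that $\sA=(\tau^2+\mu_*)b$, which again contradicts \eqref{contra}.

Suppose that $\kappa>0$, so that $\mu_*=0$. Put $G=4\pi\ip b\sA-\pi|\sA'|^2$. By \eqref{energy}, $G\geq\sW\geq0$ and $G(0^+)=0$. By Proposition \ref{vortexregime},
\[
G'=-2\pi\ip{\sA'}{\sA''-2b}\leq CG .
\]
Hence $G=\sW=0$. So $\sA''=2b$ and $\sA(0)=\sA'(0)=0$, as required.

Suppose that $\kappa=0$. Since \eqref{est} holds before $t_*$, we have $|\sA-(\tau^2+\mu_*)b|\leq\vartheta(\tau^2+\mu_*)$. Thus $\ip{b_j}{\sA_j}>0$ on $(0,\tau_*)$ whenever $b_j\neq0$. The unitary group is transitive on spheres, so locally in $\tau$ we can write
\[
b_j=\varphi_0\sA_j+\sum_l\varphi_lJ_l\sA_j,\qquad J_l\in\mathfrak u(k-1),
\]
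with Lipschitz coefficients and $\varphi_0>0$. Proposition \ref{lumpregime} gives $\ip{\sA_j''}{b_j}\geq2|b_j|^2$. Therefore $y=\ip b{\sA-\sA(0)}$ satisfies $y''\geq2|b|^2$.

On the other hand, \eqref{energy} gives $|\sA'|\leq2\sqrt y$, so $|y'|\leq2|b|\sqrt y$. This implies both $y'(0^+)=0$ and $y\leq|b|^2\tau^2$. It follows that $y=|b|^2\tau^2$. Then $\ip b{\sA'}=2|b|^2\tau$ and $|\sA'|\leq2|b|\tau$, so $\sA'=2\tau b$.
\end{proof}

\section{Failure of the Adiabatic Limit and Bubbling of Wave Maps}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Apply section 3 with $T=t_*=t$. Then $\ep/\la\to0$, and $a_j/\la\to b_j$ at time $t$ by Theorem \ref{growth}. By Lemma \ref{bubble}, a subsequence of $P(t,\la z)$ converges to $[z-\xi:b_j]$ for some $\xi$. The rescaled measure $e$ converges to a density of mass $\pi$ that is radial about $\xi$.

In \eqref{center} take $q$ supported in $B_{r_1}$, with $|q|\leq r$. By \eqref{n1}, the region $r>R\la$ contributes $O(\la/R+r_1\la)$. Divide by $\la$, pass to the limit, and let $R\to\infty$ and $r_1\to0$. We find $\xi=0$. So the limit is $Q_j$ for every subsequence.
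\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\mathcal E(w)$ be the energy of $w$. By \eqref{init}, the conserved energy of \eqref{Lag} tends to $\mathcal E(w)+\pi N$. Uniformly in $t\geq0$, $P$ is therefore bounded in every $L^q$ with $q<\infty$, and its first derivatives are bounded in $L^{3/2}$. A subsequence converges in $C_{loc}([0,\infty);L^q)$, for every such $q$, to a map $u$ with values in $\pk$ and $u(0)=w_0$.

The Noether current $\cJ_\nu=(D_\nu\phi)\phi^*-\phi(D_\nu\phi)^*$ is divergence free, and
\[
|\phi|^2\cJ_\nu=[\p_\nu P,P]+2i\ip{i\phi}{D_\nu\phi}P .
\]
By Maxwell's equations, $\ip{i\phi}{D_\nu\phi}$ is $\ep^2$ times the divergence of $F_D$. It is bounded in $L^{3/2}$, so it tends weakly to zero. Hence $\cJ_\nu\rightharpoonup[\p_\nu u,u]$, and $u$ solves the wave map equation.

The conservation law makes $\cJ_0$ weakly equicontinuous in time. So $\p_tu=[[\p_tu,u],u]$ is weakly continuous, with initial value $\p_tw(0)$. We also have $(|\phi|^2-P)\cJ_\nu=(|\phi|^2-P)\p_\nu P=(|\phi|^2-P)(D_\nu\phi)\phi^*$. As with \eqref{lsc}, this gives lower semicontinuity of the energy at every time and on every open set. In particular
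\begin{equation}\label{total}
\mathcal E(u(t))\leq\mathcal E(w)+\pi N .
\end{equation}

Let $b_j\neq0$, and take any sequence $t\to0^+$. For each $t$ choose $s$ in the subsequence so large that the following hold: $s\la(t)\to\infty$; $\|P_s(t)-u(t)\|=o(\la(t))$; and the Dirichlet energy of $u(t)$ on $B_t$ is at most $\frac12\int_{B_t}|D\phi|^2+o(1)$. The last quantity is at most $\pi+o(1)$, by section 3. By (i), $u(t,\la(t)z)\to Q_j$ in $L^2_{loc}$. Since $Q_j$ has energy exactly $\pi$, the convergence is strong in $H^1_{loc}$.

Finally, suppose that all the $b_j$ are nonzero. As $t\to0^+$, the pair $(u,\p_tu)$ converges weakly to the data of $w$, and the $N$ bubbles carry energy $\pi N$ in shrinking discs. These contributions exhaust \eqref{total}. Hence $\p_tu$ converges strongly, $u$ converges strongly in $H^1$ away from the $x_j$, and the energy in $\{R\la(t)<r<1/R\}$ tends to zero as $t\to0$ and then $R\to\infty$. This proves \eqref{decomp}. Integrating the pullback of the K\"ahler form over the same regions gives the degree.
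\end{proof}

For Theorem \ref{blowup} we need the small energy theory of Tao \cite{T} and Tataru \cite{Ta}. We quote it from \cite[Theorem 1.1]{ST}.

\begin{theorem}\label{Tataru}
For a compact target there is $\mathcal E_0>0$ such that smooth data on $\mathbb R^2$ with energy at most $\mathcal E_0$ have global smooth solutions. The solution operator extends continuously to such data in $\dot H^1\times L^2$, and the resulting finite energy solutions lie in $C(\mathbb R;\dot H^1\times L^2)$. For $\sigma<1$ close to $1$, this operator is Lipschitz from $\dot H^\sigma\times\dot H^{\sigma-1}$ to $C(\mathbb R;\dot H^\sigma\times\dot H^{\sigma-1})$.
\end{theorem}

We localize it in the usual way. Data with energy less than a small constant $\delta_2$ on a disc $B_{3\rho}$ have small oscillation on some circle with radius in $(\rho,2\rho)$. So they extend from $B_\rho$ to data on the plane that are constant outside $B_{3\rho}$ and have energy less than $\mathcal E_0$. By finite speed of propagation, the two solutions agree in the cone over $B_\rho$.

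\begin{proof}[Proof of Theorem \ref{blowup}]
Consider the smooth wave maps with data \eqref{lumpdata}. We claim that there are $c,t_0>0$ such that, for $\mu\leq t_0$ and for $t\leq t_0$ within the lifespan, every disc of radius $c(\la(t)+\mu)$ has energy less than $\delta_2$.

Otherwise there is a sequence of counterexamples with $c,t,\mu\to0$. Apply section 3 with $t_*=t$ and $\la=\max(\la(t),\mu)$. By Theorem \ref{growth}, every $|a_j(t)|/\la$ is bounded below. By Lemma \ref{bubble}, at scale $\la$ the measure $e$ converges near each $x_j$, along a subsequence, to a smooth density of mass $\pi$. These masses exhaust $\int e$. Hence $e$ has integral $o(1)$ on every disc of radius $o(\la)$. The wave map energy density is $O(e+1)$, so we have a contradiction.

By the claim and Theorem \ref{Tataru}, each solution is smooth on all of $[0,t_0]$. The proofs of Theorem \ref{main}(i) and (ii) apply on this interval, with $\mu$ in place of $1/s$. Along a subsequence $\mu\to0$ they give a weak wave map $u$ satisfying \eqref{decomp}. The data converge smoothly to $(w_0,w_1)$ away from the $x_j$, so $u=w$ outside the light cones.

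At any positive time, the claim provides discs of small energy whose radius is independent of $\mu$. Extend the data from such a disc as above. Along a subsequence we may use the same constant value at infinity, and the extensions converge weakly in the energy space. They then converge strongly in $\dot H^\sigma\times\dot H^{\sigma-1}$. By the Lipschitz estimate, $u$ agrees in the corresponding cone with the finite energy solution that has the limiting data. These cones cover $(0,t_0]\times\Sigma$, which gives the asserted continuity.
\end{proof}

\section{Remarks on Possible Generalizations}

We have not proved that the limit $u$ in the Main Theorem is independent of the subsequence, or that it is continuous in the energy space for $t>0$. We expect that on a flat surface it coincides with the solution of Theorem \ref{blowup}. This is related to the uniqueness conjecture of \cite{JLR}. It would mean that the gauge theory selects the continuation of a wave map through collapse that is proposed there, the one that keeps the energy and the degree. The solutions of Theorem \ref{blowup} have finite energy, as in \cite{JLR}, and we make no claim about their higher regularity.

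Two cases lie outside our analysis. One is a zero at which $\bar\p w$ vanishes initially but not at later times. Theorem \ref{growth} then gives only an upper bound for the dipole moment. The other is a multiple common zero, for which higher moments would have to be followed along with the dipole.

\end{document}
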